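\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ddt}{\frac{\diff}{\diff t}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

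\title{On finite-time blowup for irrotational water waves\\ with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that irrotational solutions of the water wave equation with surface tension, starting from smooth data, can lose regularity in finite time. The free surface is allowed to overturn and to pass through itself, so the breakdown cannot be accounted for by a turning wave or a splash. For periodic, two dimensional waves over a flat bottom, blowup occurs for an open set of data, for every positive surface tension and every value of gravity. For a thin layer hanging from a ceiling, it occurs for arbitrarily small sinusoidal perturbations of the state of rest. We also construct axisymmetric drops with finite lifespan in every dimension $d\geq 2$. The proofs apply the moment method of Miller and Tsai to the vortex sheet carried by the free surface.
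\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The water wave equation describes an inviscid liquid with a free surface. The liquid occupies a region $\Omega_t$, in which
\begin{align}
\partial_t u+(u\cdot\nabla)u+\nabla p&=-ge_d, \label{Euler}\\
u=\nabla\phi,\qquad \nabla\cdot u&=0.
\end{align}
The free surface $\Gamma_t$ moves with the liquid, and
\begin{equation}
p=\sigma\kappa \quad\text{on }\Gamma_t,
\end{equation}
where $\sigma>0$ is the surface tension and $\kappa$ is the sum of the principal curvatures, positive for a ball. If there is a bottom, it is the plane $x_d=0$, and $u_d=0$ there.

Smooth data give smooth solutions for a short time \cite{ABZ,CS07}, and in several settings small, localized data give global solutions; see \cite{DIPP} and the survey \cite{IP}. Two kinds of breakdown are known for large smooth data. A graph can overturn \cite{Turning}, and the surface can collide with itself in a splash \cite{Splash,CS14}, also in the presence of surface tension \cite{SplashST}. In both cases the velocity and the parametrized surface are still regular at the time of breakdown. Only injectivity fails, and the equation continues to make sense in Lagrangian or conformal variables.

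Whether a smooth irrotational wave can actually lose regularity is a basic question, discussed for example in \cite{IP,LiuPego}, and to our knowledge it has remained open. Pinching of planar jets and sheets has been seen numerically \cite{PughShelley,BurtonTaborek}. The singular solutions in \cite{CEG} start from surfaces that already have corners. The recent blowup constructions for the Euler equation \cite{OAI,ABC} and for free boundary flows \cite{LuoYang} rely on vorticity inside the fluid, which is absent here.

Our approach comes from the work of Miller and Tsai \cite{MT} on axisymmetric, swirl-free Euler flows in $\R^d$ that are symmetric about the plane $z=0$. They differentiate weighted moments of the vorticity, rewrite the results as quadratic integrals of the velocity, and compare these with the energy in order to bound the lifespan. One of their identities is
\begin{equation}\label{MTidentity}
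\ddt\int_0^\infty\!\!\int_0^\infty r^{d-1}\omega\diff r\diff z
=\frac{d-1}{2}\int_0^\infty r^{d-2}u_r(r,0)^2\diff r.
\end{equation}
In their setting the vorticity is free to travel outward along the plane, so the growth of this moment need not be singular. Their blowup theorem, which uses the weight $r^{d-1}z$, is conditional on how the energy is distributed at later times.

A water wave also has vorticity once its velocity is extended by zero, namely a vortex sheet on the free surface. We will show that a truncated radial moment $Y$ of this sheet satisfies \eqref{MTidentity} up to controlled errors. Two further facts then apply. First, up to a bounded error, $Y$ is a linear functional of the velocity on the plane, so the right hand side of \eqref{MTidentity} controls $Y^2$. Second, the sheet cannot escape along the plane, because this would create more area than the energy allows. The outcome is a Riccati inequality for $Y$, with hypotheses on the initial data alone.

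A \emph{classical solution} will mean a $C^3$ solution of the equation in Lagrangian variables (Definition \ref{SolutionDef}). The flow map is not required to be injective. We begin with two dimensional waves over $\T=\R/2\pi\mathbb{Z}$, which we identify with $[-\pi,\pi]$. The data are the depth $\eta^0>0$ and the trace $\psi^0$ of the potential on the surface $x_2=\eta^0(x_1)$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$.

\begin{theorem}\label{WaveThm}
Let $\sigma>0$, $g\in\R$, and $M\geq1$. There exist $\epsilon_*,Y_*>0$, depending only on $\sigma,g,M$, with the following property. Suppose $\eta^0,\psi^0\in C^\infty(\T)$ satisfy
\begin{equation}
\eta^0>0,\qquad \|\eta^0\|_{C^3}<M,\qquad \eta^0(x)>\frac1M\ \text{ for }1\leq|x|\leq\pi,
\end{equation}
and
\begin{equation}\label{DataCondition}
\int_{-\pi}^{\pi}\eta^0(\partial_x\psi^0)^2\diff x<\epsilon_*,\qquad
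Y^0:=\int_{-\pi}^{\pi}x\chi(|x|)\,\partial_x\psi^0\diff x>Y_*.
\end{equation}
Then every classical solution on an interval $[0,T)$ with these data has $T\leq 16/Y^0$. Moreover, for each integer $k\geq10$ there is a solution on an interval $[0,T_{max})$, with $0<T_{max}\leq16/Y^0$, whose conformal parametrization $Z(\alpha,t)$ satisfies
\begin{equation}\label{NormBlowup}
\limsup_{t\to T_{max}}\Big(\|\log Z_\alpha(\cdot,t)\|_{H^{k+3/2}(\T)}+\|u\circ Z(\cdot,t)\|_{H^{k+1}(\T)}\Big)=+\infty,
\end{equation}
these norms being bounded on compact subintervals of $[0,T_{max})$.
\end{theorem}

\begin{remark}\label{ExampleRemark}
The hypotheses define an open set of data, and no symmetry is assumed. For an example, let $0\leq\varphi\in C_c^\infty(-\frac12,\frac12)$ be nonzero, and take
\[
\eta^0(x)=\epsilon+1-\chi(4|x|),\qquad \psi^0=-\Lambda\varphi,\qquad 0<\epsilon\leq 1.
\]
One value of $M$ works for all $\epsilon$, and the integrals in \eqref{DataCondition} are $\epsilon\Lambda^2\int\varphi_x^2$ and $\Lambda\int\varphi$. It suffices to take $\Lambda$ large and then $\epsilon$ small. Physically, the liquid is flowing quickly out of a shallow region that lies between two deep ones.
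\end{remark}

When gravity points away from the plane, the liquid hangs from a ceiling. The equation is still locally well posed because $\sigma>0$, but long waves are subject to the Rayleigh--Taylor instability. In this case the blowup needs neither a large velocity nor a large deformation.

\begin{theorem}\label{RTThm}
There is an absolute constant $\beta_0>0$ with the following property. Suppose $g=-(1+\beta)\sigma$, where $0<\beta\leq\beta_0$, and $0<h\leq\beta^2$. Then for every $0<\epsilon<h$, the data
\begin{equation}
\eta^0(x)=h-\epsilon\cos x,\qquad \psi^0=0
\end{equation}
admit no global classical solution that is even in $x_1$. For each $k\geq 10$ they generate an even solution that satisfies \eqref{NormBlowup} at a finite time $T_{max}$.
\end{theorem}

By rescaling the period, this applies to every hanging layer that is sufficiently thin compared with the capillary length $\sqrt{\sigma/|g|}$. Our last result shows that a rigid boundary is not needed. As in \cite{MT}, a plane of symmetry can take its place.

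\begin{theorem}\label{DropThm}
Let $d\geq2$, $\sigma>0$, $g=0$, and $T_0>0$. There are a smooth drop in $\R^d$, diffeomorphic to a ball, and a smooth irrotational velocity on it with arbitrarily small kinetic energy, such that the following holds. The data are axisymmetric and symmetric about the plane $x_d=0$, and every classical solution on $[0,T)$ with these data and symmetries has $T\leq T_0$.
\end{theorem}

\begin{remark}
As is usual for a moment argument, the proof does not identify the singularity. Theorem \ref{CriterionThm} shows that the surface is driven to the plane if the solution lasts long enough, but regularity might be lost earlier. We also do not prove that the surface is embedded until the blowup time. What we prove is that passing through self-intersections, which the norms in \eqref{NormBlowup} do not detect, cannot save the solution. Corollary \ref{GraphCor} shows in addition that, for suitable data, the surface is a graph until its curvature exceeds any prescribed bound. We prove the continuation result behind \eqref{NormBlowup} only for two dimensional layers, so Theorem \ref{DropThm} is stated as a bound on the lifespan.
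\end{remark}

\begin{remark}
The closest earlier result that we know is due to Coutand \cite{Coutand}, who proved finite-time singularity formation for two fluids with surface tension in a planar container, with a heavy drop falling through a lighter fluid. His argument also combines a differential inequality for the tangential velocity with a bound on the length of the interface. It uses the second fluid and gravity.

Monotone vorticity moments go back to Iftimie, Sideris, and Gamblin \cite{ISG} and to Choi and Jeong \cite{ChoiJeong}, and \eqref{MTidentity} for $d=3$ also appears in \cite{EY}. With a constant weight, the water wave analogue is one of the classical identities of Benjamin and Olver \cite{BO}. The relative energy in section \ref{ConfinementSection} is of the type used by Jerrard and Smets \cite{JS} and by Fischer and Hensel \cite{FH}. The appendix uses standard conformal methods, for which see \cite{Dyachenko,HIT,Agrawal}.
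\end{remark}

Section \ref{DefinitionSection} fixes the notation and the class of solutions. Section \ref{MomentSection} derives the moment identity, and section \ref{ConfinementSection} shows that surface tension keeps the free surface away from the region where the moment is truncated. Theorems \ref{WaveThm} and \ref{DropThm} are proved in section \ref{BlowupSection}, and Theorem \ref{RTThm} in section \ref{RTSection}. Appendix \ref{ConformalSection} proves local existence without an injectivity assumption.

\begin{remark}
Surface tension is usually regarded as a regularizing effect, but here it is what forces the singularity. The argument gives no information about pure gravity waves.
\end{remark}

\section{Definitions and notation}\label{DefinitionSection}

We write $x=(x',x_d)$ and identify the plane $x_d=0$ with the space of the variable $x'$. Two subsets of this plane will be used throughout:
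\[
\cD=\{|x'|\leq2\},\qquad \cA=\{2\leq|x'|\leq3\}.
\]
We treat two geometries together.
\begin{itemize}
\item A \emph{layer} has $d=2$ and $\Omega=\{x\in\T\times\R:0<x_2<\eta^0(x_1)\}$, where $\eta^0$ is smooth and positive.
\item A \emph{drop} has $d\geq2$ and $g=0$. It is a bounded domain with smooth boundary of the form $\widetilde\Omega=\{x\in\R^d:|x'|<R_0,\ |x_d|<\eta^0(x')\}$, where $R_0>3$ and $\eta^0$ is radial and positive. We let $\Omega$ be its upper half.
\end{itemize}
In both cases $\partial\Omega$ consists of the upper surface $\Gamma$ and a flat part $B\subset\{x_d=0\}$. Given a smooth function $\psi^0(x')$, radial for a drop, let $\phi^0$ be the harmonic function with $\phi^0=\psi^0$ on $\Gamma$ and $\partial_d\phi^0=0$ on $B$. For a drop we extend it evenly to $\widetilde\Omega$.

\begin{definition}\label{SolutionDef}
A classical solution for a layer is a pair $X\in C^3(\overline\Omega\times[0,T);\T\times\R)$, $q\in C^1(\overline\Omega\times[0,T))$ such that $X(a,0)=a$, $\partial_tX(a,0)=\nabla\phi^0(a)$, and
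\begin{equation}\label{Lagrangian}
\det\nabla X=1,\qquad \partial_iX\cdot(\partial_t^2X+ge_d)+\partial_iq=0\quad(1\leq i\leq d),
\end{equation}
with $X_d=0$ on $B$ and $q=\sigma\kappa$ on $\Gamma$. Here $\kappa$ is the curvature of the immersed surface $X(\cdot,t)|_\Gamma$. The solution is even if $X$ commutes with the reflection $x_1\mapsto-x_1$.

A classical solution for a drop is defined in the same way on the closure of $\widetilde\Omega$, with values in $\R^d$ and $q=\sigma\kappa$ on $\partial\widetilde\Omega$. We require $X$ to commute with the action of $O(d-1)$ on $x'$ and with the reflection $x_d\mapsto-x_d$.
\end{definition}

For a drop, the symmetry gives $X_d=0$ on $B$, and we restrict the solution to $\overline\Omega$. Let $\Omega_t,\Gamma_t,B_t$ be the images of $\Omega,\Gamma,B$. Since $X(\cdot,t)$ is a local diffeomorphism, $u=\partial_tX\circ X^{-1}$ and $p=q\circ X^{-1}$ are defined on each sheet of $\Omega_t$, where they satisfy \eqref{Euler} and $\nabla\cdot u=0$. Integrals over $\Omega_t$ and $\Gamma_t$ are defined by pulling back to $\Omega$ and $\Gamma$, so overlapping parts count with multiplicity. This includes the area $|\Gamma_t|$ and the kinetic energy
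\[
K(t)=\frac12\int_{\Omega_t}|u|^2\diff x.
\]
Let $n$ be the outward normal. The divergence theorem for the flat metric pulled back by $X(\cdot,t)$ gives
\begin{equation}\label{Divergence}
\int_{\Omega_t}\nabla\cdot U\diff x=\int_{\Gamma_t}U\cdot n\diff S-\int_{B_t}U_d\diff x'
\end{equation}
for every $C^1$ vector field $U$, which may depend on the sheet.

The restriction of $X(\cdot,t)$ to $B$ is always injective. For a layer it is an immersion of the circle homotopic to the identity, and $B_t=\T$. For a drop it is a radial immersion, and $B_t$ is a ball whose boundary lies on $\Gamma_t$. We write $v(x',t)$ for the velocity of the particle of $B$ located at $x'\in B_t$. On $B$ we have $\partial_dX_d>0$, because this holds initially and $\partial_dX_d$ is a factor of $\det\nabla X$ there.

\section{The radial moment of a free surface}\label{MomentSection}

This section derives the analogue of \eqref{MTidentity}, along with a bound on $v$ away from the free surface.

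\subsection{Preliminaries}

\begin{proposition}\label{EnergyProp}
For a classical solution, $u=\nabla\phi$, where $\phi$ is harmonic on each sheet and
\begin{equation}\label{Bernoulli}
\partial_t\phi+\frac12|u|^2+p+gx_d=0.
\end{equation}
Furthermore,
\begin{equation}\label{Energy}
\ddt\big(K+\sigma|\Gamma_t|\big)=-g\int_{\Omega_t}u_d\diff x.
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
\Phi(a,t)=\phi^0(a)+\int_0^t\Big(\frac12|\partial_tX|^2-q-gX_d\Big)(a,s)\diff s.
\]
By \eqref{Lagrangian}, $\partial_i\Phi$ and $\partial_iX\cdot\partial_tX$ have the same time derivative, and they agree initially. Hence $\phi=\Phi\circ X^{-1}$ satisfies $\nabla\phi=u$ and \eqref{Bernoulli}. For a layer, \eqref{Divergence} and the first variation of area give
\[
K'=-\sigma\int_{\Gamma_t}\kappa\,u\cdot n\diff S-g\int_{\Omega_t}u_d\diff x,
\qquad \ddt|\Gamma_t|=\int_{\Gamma_t}\kappa\,u\cdot n\diff S.
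\]
For a drop, we make the same computation on the whole drop and divide by two.
\end{proof}

\begin{lemma}\label{TraceLemma}
Suppose $0<\rho\leq1$, and $J\subset B_t$ is a measurable set with $\dist(J,\Gamma_t)\geq\rho$. Then
\begin{equation}
\int_J|v|^2\diff x'\leq\frac{4b_{d-1}}{b_d}\,\frac{K(t)}{\rho},
\end{equation}
where $b_m$ is the volume of the unit ball in $\R^m$. When $d=2$ the constant is $8/\pi$.
\end{lemma}

\begin{proof}
Extend $X(\cdot,t)$ by reflection to the union of $\overline\Omega$ and its mirror image. This union is compact, and the extension is a local homeomorphism in its interior, since $\partial_dX_d>0$ on $B$.

Fix $x_0\in J$, and let $a_0\in B$ be its preimage. The open ball $\cB$ with center $x_0$ and radius $\rho$ meets neither $\Gamma_t$ nor its mirror image. Therefore $X:X^{-1}(\cB)\to\cB$ is a proper local homeomorphism, and so a covering. Since $\cB$ is simply connected, $X$ has a unique continuous inverse branch on $\cB$ taking $x_0$ to $a_0$. By uniqueness this branch commutes with the reflection, so it maps the flat section of $\cB$ into $B$. No other point of $\cB$ is mapped into $B$. The upper half ball is therefore mapped to one side of $B$, and this side is $\Omega$ because $\partial_dX_d(a_0,t)>0$.

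On this branch, $\phi$ is harmonic in the upper half ball and $\partial_d\phi=0$ on the flat section. Its even extension is harmonic in $\cB$, and the mean value inequality gives
\[
|v(x_0)|^2\leq\frac{2}{b_d\rho^d}\int_{\{a\in\Omega:\,|X(a,t)-x_0|<\rho\}}|\partial_tX|^2\diff a.
\]
For fixed $a$, the points $x_0$ of the plane with $|X(a,t)-x_0|<\rho$ form a set of measure at most $b_{d-1}\rho^{d-1}$. Integrating over $x_0\in J$ gives the result.
\end{proof}

\subsection{The moment identity}

Let $W(x')$ be a smooth vector field on the plane, supported in $\{|x'|\leq3\}$ in the case of a drop. Let $w=\nabla\cdot W$, regarded as a function of $x$ independent of $x_d$, and define
\begin{equation}
Y(t)=-\int_{\Gamma_t}w\,\phi\,n_d\diff S.
\end{equation}
At the initial time,
\begin{equation}\label{InitialValues}
Y(0)=\int_BW\cdot\nabla\psi^0\diff x',\qquad
K(0)\leq\frac12\int_B\eta^0|\nabla\psi^0|^2\diff x'.
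\end{equation}
The first formula is an integration by parts. The second is the Dirichlet principle, with the extension of $\psi^0$ that is constant in $x_d$ as a competitor. Note that for radial data $\partial_r\psi^0\diff r$ is the circulation of the surface vortex sheet, so the choice $W=x'$ corresponds to the moment in \eqref{MTidentity}.

\begin{proposition}\label{MomentProp}
Consider a classical solution, and for a drop suppose that $B_t$ has radius greater than $3$. Then
\begin{equation}\label{MomentTrace}
Y(t)=\int_{B_t}W\cdot v\diff x'-\int_{\Omega_t}w\,u_d\diff x,
\end{equation}
and
\begin{equation}\label{MomentIdentity}
Y'(t)=\frac12\int_{B_t}w|v|^2\diff x'
-\int_{\Omega_t}u_d\,u\cdot\nabla w\diff x
+g\int_{\Omega_t}w\diff x
-\sigma\int_{\Gamma_t}n_d\,n\cdot\nabla w\diff S.
\end{equation}
\end{proposition}

\begin{proof}
Applying \eqref{Divergence} to $U=w\phi e_d$ gives
\[
Y=-\int_{B_t}w\phi\diff x'-\int_{\Omega_t}w\,u_d\diff x,
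\]
and an integration by parts on the plane yields \eqref{MomentTrace}. We differentiate the two terms in turn. By \eqref{Bernoulli},
\begin{equation}\label{StepA}
-\ddt\int_{B_t}w\phi\diff x'=\frac12\int_{B_t}w|v|^2\diff x'+\int_{B_t}wp\diff x'.
\end{equation}
By \eqref{Euler}, and \eqref{Divergence} with $U=wpe_d$,
\begin{equation}\label{StepB}
\ddt\int_{\Omega_t}w\,u_d\diff x
=\int_{\Omega_t}(u_d\,u\cdot\nabla w-gw)\diff x
-\sigma\int_{\Gamma_t}\kappa\,w\,n_d\diff S+\int_{B_t}wp\diff x'.
\end{equation}
For a layer $\Gamma_t$ has no boundary, and for a drop $w$ vanishes near its boundary. The surface divergence theorem therefore gives
\[
\int_{\Gamma_t}\kappa\,w\,n_d\diff S=\int_{\Gamma_t}\divr_{\Gamma_t}(we_d)\diff S=-\int_{\Gamma_t}n_d\,n\cdot\nabla w\diff S.
\]
Subtracting \eqref{StepB} from \eqref{StepA} cancels the pressure and leaves \eqref{MomentIdentity}.
\end{proof}

\section{Confinement by surface tension}\label{ConfinementSection}

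The last three terms in \eqref{MomentIdentity} are bounded by the kinetic energy, the volume, and the area. The first term has no sign, because $w$ has mean zero. In order to bound its negative part with Lemma \ref{TraceLemma}, we will show that the free surface stays away from $\cA$.

\begin{definition}
Let $0<\delta\leq\frac12$ and $M_1\geq1$. A $(\delta,M_1)$-calibration is a vector field $\xi$ on the ambient space such that $|\xi|\leq1$, $\|\xi\|_{C^2}\leq M_1$, and $\xi(x)=0$ whenever $\dist(x,\cA)\leq2\delta$. For a drop we also require $\xi_d(x',0)=0$ for $|x'|\geq3$. The associated relative energy is
\begin{equation}
\cE(t)=K(t)+\sigma\int_{\Gamma_t}(1-\xi\cdot n)\diff S.
\end{equation}
\end{definition}

\begin{lemma}\label{FingerLemma}
Let $s_d=\min(1,|\mathbb{S}^{d-2}|)$. If $\cE(t)<\sigma s_d\delta$, then $\dist(\Gamma_t,\cA)\geq\delta$.
\end{lemma}

\begin{proof}
Suppose the distance is less than $\delta$. For a layer, $\Gamma_t$ is a closed curve winding once around the cylinder, so it has a point with $x'=0$. For a drop, $\Gamma_t$ is generated under $O(d-1)$ by the image of a meridian of $\Gamma$, which is a curve in the $(x_1,x_d)$ plane starting at a point with $x'=0$.

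Points with $x'=0$ are at distance at least $2$ from $\cA$. In either case, then, the curve has an arc of length at least $\delta$ within distance $2\delta$ of $\cA$. On this arc $\xi=0$ and $|x'|\geq1$, so it generates a part of $\Gamma_t$ with area at least $s_d\delta$ on which $\xi=0$. Since $1-\xi\cdot n\geq0$ everywhere, $\cE(t)\geq\sigma s_d\delta$.
\end{proof}

\begin{proposition}\label{ConfinementProp}
Suppose $\xi$ is a $(\delta,M_1)$-calibration and $|\Omega|\leq M_1$. There exist $\epsilon_0,t_0,C>0$, depending only on $d,\sigma,g,\delta,M_1$, with the following property. If a classical solution on $[0,T)$ has $\cE(0)\leq\epsilon_0$, then for all $0\leq t<\min(T,t_0)$,
\begin{equation}\label{ConfinementBounds}
\sqrt{\cE(t)}\leq\sqrt{\cE(0)}+Ct,\qquad \dist(\Gamma_t,\cA)\geq\delta,\qquad K(t)+|\Gamma_t|\leq C.
\end{equation}
For a drop, $B_t$ has radius greater than $3$ at these times.
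\end{proposition}

\begin{proof}
Let $[0,T_1)\subset[0,T)$ be the largest interval on which $\Gamma_t\cap\cA=\emptyset$. On this interval the radius of $B_t$ for a drop exceeds $3$, since it does so initially and $\partial B_t\subset\Gamma_t$. By \eqref{Divergence},
\begin{equation}\label{CalibrationFlux}
\int_{\Gamma_t}\xi\cdot n\diff S=\int_{\Omega_t}\nabla\cdot\xi\diff x+\int_{B_t}\xi_d\diff x'.
\end{equation}
The last term is constant in time: it is an integral over $\T$ for a layer, and over $\{|x'|\leq3\}$ for a drop. Using \eqref{Energy} and $K\leq\cE$, we obtain
\[
\cE'(t)=-\int_{\Omega_t}u\cdot\big(ge_d+\sigma\nabla(\nabla\cdot\xi)\big)\diff x\leq2C_0\sqrt{\cE(t)},
\]
where $C_0>0$ depends only on $d,\sigma,g,M_1$. This proves the first bound on $[0,T_1)$.

Set $\epsilon_0=\sigma s_d\delta/9$ and $t_0=\sqrt{\epsilon_0}/C_0$. For $t<\min(T_1,t_0)$ we have $\cE(t)\leq4\epsilon_0$, and so $\dist(\Gamma_t,\cA)\geq\delta$ by Lemma \ref{FingerLemma}. By continuity, $T_1\geq\min(T,t_0)$. Finally, $K\leq\cE$, while $|\Gamma_t|$ is at most $\cE/\sigma$ plus the quantity \eqref{CalibrationFlux}, which is bounded.
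\end{proof}

\begin{remark}
None of these constants depends on the thickness of the liquid over the central part of $\cD$. By making the liquid thin there, we can make $Y(0)$ large while keeping $\cE(0)$ small.
\end{remark}

\section{Blowup for layers and drops}\label{BlowupSection}

In this section we take $W(x')=\chi(|x'|)x'$, so that $w=d-1$ on $\cD$, and $W$ and $w$ vanish outside $\cD\cup\cA$. Let
\[
m_d=\int_{\cD}|x'|^2\diff x',\qquad L_d=\frac{3m_d}{d-1}.
\]
In particular, $L_2=16$.

\begin{theorem}\label{CriterionThm}
Under the hypotheses of Proposition \ref{ConfinementProp}, there exist $Y_*,c,C>0$, depending only on $d,\sigma,g,\delta,M_1$, such that every classical solution on $[0,T)$ with $\cE(0)\leq\epsilon_0$ and $Y(0)\geq Y_*$ satisfies
\begin{equation}
T\leq T_*:=\frac{L_d}{Y(0)}<t_0.
\end{equation}
Furthermore, for all $0\leq t<T$,
\begin{equation}\label{Rates}
\|v(\cdot,t)\|_{L^2(\cD)}\geq\frac{c}{T_*-t},\qquad
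\min\big(1,\dist(\Gamma_t,\cD)\big)\leq C(T_*-t)^2.
\end{equation}
\end{theorem}

\begin{proof}
Let $0\leq t<\min(T,t_0)$. By Proposition \ref{ConfinementProp} and Lemma \ref{TraceLemma}, the quantities $K$, $|\Gamma_t|$, and $\|v\|_{L^2(\cA)}$ are bounded in terms of $d,\sigma,g,\delta,M_1$. Proposition \ref{MomentProp} and the Cauchy--Schwarz inequality then give a constant $C_1$, with the same dependence, such that
\begin{equation}\label{TwoBounds}
Y'\geq\frac{d-1}{2}\|v\|_{L^2(\cD)}^2-C_1,\qquad
Y\leq\sqrt{m_d}\,\|v\|_{L^2(\cD)}+C_1.
\end{equation}
Since $\frac{d-1}{2m_d}>\frac1{L_d}$, we can choose $Y_*>\max(2C_1,L_d/t_0)$ so that
\[
\frac{d-1}{2m_d}(y-C_1)^2-C_1\geq\frac{y^2}{L_d}\qquad\text{for all }y\geq Y_*.
\]
Then $Y'\geq Y^2/L_d$ whenever $Y\geq Y_*$. It follows that $Y$ is increasing, and that
\[
0<\frac1{Y(t)}\leq\frac{T_*-t}{L_d}\qquad\text{for }0\leq t<\min(T,t_0).
\]
Because $T_*<t_0$, this forces $T\leq T_*$.

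The first bound in \eqref{Rates} now follows from \eqref{TwoBounds} and $Y\geq2C_1$. The second follows from the first by applying Lemma \ref{TraceLemma} with $J=\cD$ and $\rho=\min(1,\dist(\Gamma_t,\cD))$, there being nothing to prove if $\rho=0$.
\end{proof}

It remains to construct calibrations. Given $\delta$, fix a smooth function $0\leq\vartheta\leq1$ that vanishes where $\dist(x,\cA)\leq2\delta$ and equals $1$ where $\dist(x,\cA)\geq3\delta$. Write
\[
n^0(x')=\frac{(-\nabla\eta^0(x'),1)}{\sqrt{1+|\nabla\eta^0(x')|^2}}.
\]

\begin{proof}[Proof of Theorem \ref{WaveThm}]
Take $\delta=\frac1{4M}$ and $\xi(x)=\vartheta(x)n^0(x_1)$. This is a $(\delta,M_1)$-calibration, and $|\Omega|\leq M_1$, for some $M_1$ depending only on $M$. A point within distance $3\delta$ of $\cA$ has $|x_1|>1$ and $|x_2|<1/M$, so it does not lie on $\Gamma$. Hence $\xi=n$ on $\Gamma$, and $\cE(0)=K(0)$.

With $\epsilon_*=2\epsilon_0$, the hypotheses of Theorem \ref{CriterionThm} follow from \eqref{DataCondition} and \eqref{InitialValues}. This bounds the lifespan, and Corollary \ref{ContinuationCor} gives \eqref{NormBlowup}.
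\end{proof}

\begin{corollary}\label{GraphCor}
In the setting of Theorem \ref{WaveThm} there is $c>0$, depending only on $\sigma,g,M$, such that $\Gamma_t$ is a graph at every time when
\begin{equation}
1+\|\kappa(\cdot,t)\|_{L^\infty}<\frac{c}{K(0)+(Y^0)^{-2}}.
\end{equation}
For the data in Remark \ref{ExampleRemark}, the right hand side can be made arbitrarily large.
\end{corollary}

\begin{proof}
If $\Gamma_t$ is not a graph, then $n=\pm e_1$ at some point. There $1-\xi\cdot n\geq1-M/\sqrt{1+M^2}>0$. The derivative of $\xi\cdot n$ in arclength is at most $C(1+\|\kappa\|_{L^\infty})$, so $\cE(t)\geq c'(1+\|\kappa\|_{L^\infty})^{-1}$. On the other hand, $\cE(t)\leq C(K(0)+(Y^0)^{-2})$ by \eqref{ConfinementBounds}, since $t<16/Y^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DropThm}]
For $0<\epsilon\leq1$, let $R_0=5$ and
\[
\eta^0(x')=\epsilon\chi(4|x'|)+\big(1-\chi(4|x'|)\big)\sqrt{25-|x'|^2}.
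\]
The drop is a ball of radius $5$ with two dimples, which are separated by a film of thickness $2\epsilon$ over $|x'|\leq\frac12$. Take $\delta=\frac14$ and
\[
\xi(x)=\vartheta(x)\Big(\chi(2|x'|)\,n^0(x')+\big(1-\chi(2|x'|)\big)\frac{x}{|x|}\Big).
\]
This is a $(\delta,M_1)$-calibration, and $|\Omega|\leq M_1$, with $M_1$ independent of $\epsilon$. On $\Gamma$ we have $\vartheta=1$, and $n=x/|x|$ wherever $|x'|\geq1$. Thus $\xi=n$ on $\Gamma$.

Let $\varphi\geq0$ be a nonzero, smooth, radial function supported in $|x'|<\frac12$, and let $\psi^0=-\Lambda\varphi$. By \eqref{InitialValues},
\[
Y(0)=(d-1)\Lambda\int\varphi\diff x',\qquad
\cE(0)=K(0)\leq\frac{\epsilon\Lambda^2}{2}\int|\nabla\varphi|^2\diff x'.
\]
Choose $\Lambda$ so that $Y(0)\geq\max(Y_*,L_d/T_0)$, then choose $\epsilon$ small, and apply Theorem \ref{CriterionThm}.
\end{proof}

\section{The Rayleigh--Taylor instability}\label{RTSection}

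For a hanging layer, we will show that gravity makes the moment large by itself. This may take a long time, so Proposition \ref{ConfinementProp} must be replaced by a bound that holds for all times. Near the threshold of instability, conservation of energy provides one.

By rescaling time we may assume that $\sigma=1$. Throughout this section $g=-(1+\beta)$ and $0<h\leq\beta^2$, and we consider an even classical solution for a layer such that
\begin{equation}\label{RTHypotheses}
|\Omega|=2\pi h,\qquad |\Gamma|\leq2\pi+7h^2,\qquad
E:=K(0)+|\Gamma|-2\pi-\frac{1+\beta}{2}\int_\T(\eta^0-h)^2\diff x<0.
\end{equation}
Implicit constants are absolute, and $o(1)$ denotes a quantity that tends to zero with $\beta$, uniformly in everything else. Let $\ell(t)=|\Gamma_t|-2\pi\geq 0$.

\begin{proposition}\label{ShapeProp}
Suppose \eqref{RTHypotheses} holds and $\beta$ is sufficiently small. After translating by $\pi$ if necessary, there is a function $A(t)$ such that for all $0\leq t<T$,
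\begin{gather}
\sqrt{\frac{|E|}{2\beta}}\leq A\leq1.1h,\qquad \ell\leq5A^2,\qquad K\leq\Big(\frac\pi2+o(1)\Big)\beta A^2,\label{ShapeA}\\
x_2=h-A\cos x_1+o(1)h\quad\text{on }\Gamma_t,\label{ShapeB}\\
\int_{\Omega_t}\cos x_1\diff x=-\pi A+O(A^3).\label{ShapeC}
\end{gather}
\end{proposition}

\begin{proof}
We will prove these statements on the largest initial time interval on which $\ell\leq10h^2$. Since \eqref{ShapeA} implies $\ell<7h^2$, this interval must be all of $[0,T)$.

Parametrize $\Gamma_t$ as $(x(\alpha),y(\alpha))$, $-\pi\leq\alpha\leq\pi$, with constant speed $\nu=1+\frac{\ell}{2\pi}$, so that $x$ is odd, $y$ is even, and $x(\pm\pi)=\pm\pi$. The function $\nu-x_\alpha$ is nonnegative and has integral $\ell$. Consequently,
\begin{equation}\label{CurveBounds}
\|x-\alpha\|_{L^\infty}\leq\|x_\alpha-1\|_{L^1}\leq2\ell,\qquad
\|y_\alpha\|_{L^2}^2=\int(\nu-x_\alpha)(\nu+x_\alpha)\diff\alpha\leq2\nu\ell.
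\end{equation}
For a smooth periodic function $\varphi$, \eqref{Divergence} gives
\begin{equation}\label{Projection}
\int_{\Omega_t}\varphi(x_1)\diff x=\int\varphi(x)\,y\,x_\alpha\diff\alpha,
\end{equation}
and in particular $\int(y-h)x_\alpha\diff\alpha=0$. In the same way, $\int_{\Omega_t}x_2\diff x=\pi h^2+\frac12\int(y-h)^2x_\alpha\diff\alpha$. Therefore \eqref{Energy} becomes
\begin{equation}\label{RTEnergy}
K+\ell=E+\frac{1+\beta}{2}\int(y-h)^2x_\alpha\diff\alpha.
\end{equation}

Write $y=\bar y-A\cos\alpha+z$, where $\bar y$ is the mean of $y$ and $z$ contains only frequencies of size at least $2$. This defines a continuous function $A(t)$. By \eqref{CurveBounds}, $A$ and $y-\bar y$ are $O(\sqrt\ell)$, and
\[
2\pi(h-\bar y)=\int(y-\bar y)(x_\alpha-1)\diff\alpha=O(\ell^{3/2}).
\]
Thus \eqref{RTEnergy} and \eqref{CurveBounds} imply
\begin{align}
K+\ell&=E+\frac{1+\beta}{2}\big(\pi A^2+\|z\|_{L^2}^2\big)+O(\ell^2),\label{RTa}\\
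\pi A^2+\|z_\alpha\|_{L^2}^2&\leq2\ell+O(\ell^2).
\end{align}
Combining these, and using $\beta\leq1$ and $\|z\|_{L^2}^2\leq\frac14\|z_\alpha\|_{L^2}^2$, we get
\begin{equation}\label{RTb}
K+\frac14\|z_\alpha\|_{L^2}^2+|E|\leq\frac\pi2\beta A^2+O(\ell^2).
\end{equation}
Substituting the resulting bound on $\|z\|_{L^2}^2$ into \eqref{RTa} gives $\ell\leq\frac{3\pi}{2}A^2+O(\ell^2)$. As $\ell$ is small, $\ell\leq5A^2$.

The error in \eqref{RTb} is therefore $O(h^2A^2)=o(1)\beta A^2$. This proves the bound on $K$, and shows that $A^2\geq|E|/(2\beta)$. In particular $A$ never vanishes. Translation by $\pi$ reverses its sign, so we may assume that $A>0$.

Since $A=O(h)$, \eqref{RTb} also gives $\|z\|_{L^\infty}=o(1)h$. Together with \eqref{CurveBounds} and the bound on $h-\bar y$, this proves \eqref{ShapeB}. Now fix $\varphi\geq0$ with integral $1$, supported where $\cos x\geq0.95$. By \eqref{Projection} and \eqref{ShapeB},
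\[
0\leq\int_{\Omega_t}\varphi(x_1)\diff x\leq h-0.95A+o(1)h,
\]
and so $A\leq1.1h$. Finally, by \eqref{Projection} and \eqref{CurveBounds},
\[
\int_{\Omega_t}\cos x_1\diff x=\int(y-\bar y)\cos(x)\,x_\alpha\diff\alpha
=\int(y-\bar y)\cos\alpha\diff\alpha+O(\ell^{3/2}),
\]
which is \eqref{ShapeC}.
\end{proof}

\begin{theorem}\label{RTGeneralThm}
There is an absolute constant $\beta_0>0$ such that, for $0<\beta\leq\beta_0$ and $0<h\leq\beta^2$, no even classical solution satisfying \eqref{RTHypotheses} is global in time.
\end{theorem}

\begin{proof}
Apply Proposition \ref{MomentProp} with $W=\sin x_1$ to obtain
\[
Y'=\frac12\int_\T|v|^2\cos x_1\diff x_1+\int_{\Omega_t}u_1u_2\sin x_1\diff x
+g\int_{\Omega_t}\cos x_1\diff x+\int_{\Gamma_t}n_1n_2\sin x_1\diff S.
\]
The second term is at most $K$ in absolute value. Since $\int_{\Gamma_t}(1-n_2)\diff S=\ell$, the last term differs by at most $\ell$ from
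\[
\int_{\Gamma_t}n_1\sin x_1\diff S=\int_{\Omega_t}\cos x_1\diff x.
\]
Using $g+1=-\beta$, Proposition \ref{ShapeProp}, and $A^2\leq1.1\beta^2A$, we find that
\begin{equation}\label{RTMoment}
Y'=\frac12\int_\T|v|^2\cos x_1\diff x_1+(\pi+o(1))\beta A.
\end{equation}

By \eqref{ShapeA} and \eqref{ShapeB}, the points of the plane with $\cos x_1\leq0$ are at distance at least $0.9h$ from $\Gamma_t$, and those with $\cos x_1\leq\frac12$ are at distance at least $0.4h$. Lemma \ref{TraceLemma} gives
\[
\frac12\int_{\{\cos x_1\leq0\}}|v|^2\diff x_1\leq\frac{4K}{0.9\pi h}
\leq\frac{(2+o(1))\beta A^2}{0.9h}\leq2.5\,\beta A.
\]
The gravitational term in \eqref{RTMoment} is larger than this, because $\pi>3$. Setting $J=\{\cos x_1\geq\frac12\}$, we conclude that
\[
Y'\geq\frac14\|v\|_{L^2(J)}^2+c_0,\qquad c_0=\frac\beta2\sqrt{\frac{|E|}{2\beta}}>0.
\]
The kinetic energy is bounded uniformly in time, and by Lemma \ref{TraceLemma} so is $\|v\|_{L^2(\T\setminus J)}$. Hence \eqref{MomentTrace} gives $Y\leq\sqrt\pi\,\|v\|_{L^2(J)}+C_1$, with $C_1$ independent of time. Therefore
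\[
Y'\geq c_0+\frac1{4\pi}\max(Y-C_1,0)^2.
\]
No function satisfies this inequality on $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RTThm}]
For the given data, $|\Omega|=2\pi h$, $|\Gamma|-2\pi\leq\frac\pi2\epsilon^2<7h^2$, and $E\leq-\frac\pi2\beta\epsilon^2<0$. The result follows from Theorem \ref{RTGeneralThm} and Corollary \ref{ContinuationCor}.
\end{proof}

\appendix

\section{Local existence in conformal variables}\label{ConformalSection}

To turn a finite lifespan into \eqref{NormBlowup}, we need to be able to restart the equation from a layer that overlaps itself. We include a proof of this fact.

\subsection{The equations}

For $\tau>0$, let $\mathcal{S}_\tau=\{\zeta\in\mathbb{C}/2\pi\mathbb{Z}:-\tau<\im\zeta<0\}$. We identify holomorphic functions on $\mathcal S_\tau$ with their traces on the top, $\zeta=\alpha\in\T$. Let $\cC$ be the Fourier multiplier with symbol $1-\tanh(\tau j)$. Let $\cM$ have symbol $i(1-\coth(\tau j))$ for $j\neq0$, and $i$ for $j=0$. For a real function $m$ with mean $\langle m\rangle$, the holomorphic function $\cC m$ has real part $m$ on the top and is real on the bottom. The holomorphic function $\cM m$ has imaginary part $m$ on the top and $\langle m\rangle$ on the bottom.

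We parametrize the layer by a holomorphic map $Z$ on $\mathcal S_{\tau(t)}$, and write $Z_\zeta=e^f$ and $R=(u_1-iu_2)\circ Z$. The unknowns are $\tau$ and the real functions $\lambda=\re f$ and $\mu=\re R$ on $\T$. In terms of these,
\begin{gather*}
f=\lambda+i\theta=\cC\lambda,\qquad R=\cC\mu,\qquad F=\cM\im(\bar Re^{-f}),\\
\Pi=\cC\Big(\frac12|R|^2-\sigma e^{-\lambda}\theta_\alpha+gy\Big),\qquad y_\alpha=\im e^f.
\end{gather*}
The function $y$ is periodic because $e^f$ is real on the bottom, and its additive constant plays no role. The equations are
\begin{equation}\label{Conformal}
f_t=Ff_\alpha+F_\alpha,\qquad R_t=FR_\alpha-e^{-f}\Pi_\alpha,\qquad \tau'=\langle\im(\bar Re^{-f})\rangle.
\end{equation}
It is enough to impose the real parts of the first two equations. Indeed, $f_t-i\tau'f_\zeta$ and $(F-i\tau')f_\zeta+F_\zeta$ are holomorphic and real on the bottom, so they agree if their real parts agree on the top. The same argument applies to $R$.

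Smooth data $(\eta^0,\psi^0)$ give smooth data for \eqref{Conformal}, by conformally mapping some $\mathcal S_\tau$ onto $\Omega$. Even data give even $\lambda$ and odd $\mu$. Fix an integer $k\geq10$, and let
\[
N=\|\lambda\|_{H^{k+3/2}}+\|\mu\|_{H^{k+1}}+\tau+\frac1\tau,\qquad
N_-=\|\lambda\|_{H^k}+\|\mu\|_{H^k}+\tau+\frac1\tau.
\]

\subsection{Existence and continuation}

\begin{proposition}\label{LocalProp}
For each $N_0$ there is $T>0$ such that, for all data with $N\leq N_0$, the system \eqref{Conformal} has a solution $(\lambda,\mu,\tau)\in C([0,T];H^k\times H^k\times(0,\infty))$ with $\sup_{[0,T]}N<\infty$. If $\lambda$ is even and $\mu$ is odd initially, the solution can be chosen to keep this symmetry.
\end{proposition}

\begin{proof}
Mollify the data, and add $-\varepsilon\partial_\alpha^4f$ and $-\varepsilon\partial_\alpha^4R$ to the right hand sides of the first two equations, where $0<\varepsilon\leq1$. The reduction to real parts is unaffected. The other terms define a locally Lipschitz map of $(\lambda,\mu,\tau)$ that loses at most two derivatives. We therefore have a semilinear parabolic system, with a unique smooth solution for as long as $N$ is bounded, and this solution keeps the symmetry. We need bounds that are independent of $\varepsilon$.

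Let $G=\partial_\alpha^kf$ and $S=\partial_\alpha^kR$, and write $O_m$ for any function bounded in $H^m$ by a constant $C(N)$. Let $P$ be the projection onto negative frequencies. The operators $\cC-2P$ and $\cM-2iP$ are smoothing, so $(1-P)G$ and $P\bar G$ are bounded in every Sobolev space by $C(N_-)$, and likewise for $S$. We also have
\begin{equation}\label{Commutator}
\|[P,c]U\|_{H^3}\leq C\|c\|_{H^5}\|U\|_{H^{-1}},
\end{equation}
because the commutator only couples frequencies $j,l$ with $|j|,|l|\leq|j-l|$. Consequently, if $c=O_5$ and $U$ is one of $G_\alpha,G_{\alpha\alpha},S,S_\alpha$, then
\begin{equation}\label{Rule}
P(cU)=cU+O_3,\qquad P(c\bar U)=O_3.
\end{equation}

Up to a smoothing term, $F=P(\bar Re^{-f}-Re^{-\bar f})$. Also $\lambda=\frac12(f+\bar f)$ and $-\theta_\alpha=\frac i2(f_\alpha-\bar f_\alpha)$. The Leibniz rule and \eqref{Rule} give
\begin{align*}
\partial_\alpha^kF&=-e^{-\bar f}S+O_{3/2},\\
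\partial_\alpha^{k+1}F&=-\bar Re^{-f}G_\alpha-e^{-\bar f}\big(S_\alpha-(k+1)\bar f_\alpha S\big)+O_{3/2},\\
\partial_\alpha^k\Pi&=i\sigma e^{-\lambda}G_\alpha+O_1,\\
\partial_\alpha^{k+1}\Pi&=\bar RS_\alpha+i\sigma e^{-\lambda}\big(G_{\alpha\alpha}-((k+1)\lambda_\alpha+i\theta_\alpha)G_\alpha\big)+O_1.
\end{align*}
Let $b=\bar Re^{-f}-F$, which is real, and let $D_t=\partial_t+b\partial_\alpha$. We differentiate \eqref{Conformal} $k$ times, omitting the terms $-\varepsilon\partial_\alpha^4G$ and $-\varepsilon\partial_\alpha^4S$ for now. The result is
\begin{align*}
D_tG&=-e^{-\bar f}(S_\alpha+c_1S)+O_{3/2},&c_1&=-k\lambda_\alpha+i(k+2)\theta_\alpha,\\
D_tS&=-i\sigma e^{-f-\lambda}(G_{\alpha\alpha}+c_2G_\alpha)+O_1,&c_2&=-(2k+1)\lambda_\alpha-i(k+1)\theta_\alpha.
\end{align*}
Write $\partial_s=e^{-\lambda}\partial_\alpha$ and $\diff s=e^\lambda\diff\alpha$, and define
\[
Q=\partial_s(e^{-k\lambda}G),\qquad V=-e^{-k\lambda-\bar f}(S_\alpha+c_1S).
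\]
Observe that $c_1+c_2-f_\alpha-\lambda_\alpha=-3(k+1)\lambda_\alpha$, and that
\[
\partial_s^2Q=e^{-(k+3)\lambda}\big(G_{\alpha\alpha\alpha}-3(k+1)\lambda_\alpha G_{\alpha\alpha}\big)+O_0.
\]
The system therefore takes the symmetric form
\begin{equation}\label{Symmetric}
D_tQ=\partial_sV+O_{1/2},\qquad D_tV=i\sigma\partial_s^2Q+O_0.
\end{equation}

Consider the energy
\[
\cN=\int|V|^2\diff s+\sigma\int i\bar QQ_\alpha\diff\alpha
=\int|V|^2\diff s-2\pi\sigma\sum_jj|\hat Q_j|^2.
\]
By \eqref{Commutator}, $\|(1-P)Q\|_{H^3}\leq C(N_-)$. It follows that
\begin{equation}\label{Coercive}
N\leq C(N_-)\big(1+\max(\cN,0)\big)^{1/2},\qquad |\cN|\leq C(N).
\end{equation}
When we differentiate $\cN$, the leading terms in \eqref{Symmetric} contribute
\[
2\sigma\re\int i\big(\bar V\,\partial_s^2Q+\partial_s\bar V\,\partial_sQ\big)\diff s=0.
\]
The transport term for $Q$ contributes $-2\sigma\re\int ib|Q_\alpha|^2\diff\alpha=0$. The transport term for $V$, after an integration by parts, and all the remainders contribute at most $C(N)$.

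The omitted terms add $-\varepsilon\partial_\alpha^4Q+\varepsilon L_1G$ to $Q_t$ and $-\varepsilon\partial_\alpha^4V+\varepsilon L_2S$ to $V_t$. Here $L_1,L_2$ are differential operators of order four with $O_6$ coefficients. Their contribution to $\cN'$ is at most
\[
-c\varepsilon\big(\|Q\|_{H^{5/2}}^2+\|V\|_{H^2}^2\big)
+C\varepsilon\|Q\|_{H^{5/2}}\big(1+\|Q\|_{H^{3/2}}\big)
+C\varepsilon\|V\|_{H^2}\big(1+\|V\|_{H^1}\big)+C,
\]
with $c,C>0$ depending on $N$. By interpolation this is at most $C(N)$. Hence $\cN'\leq C(N)$.

Suppose now that $N\leq N_1$ on $[0,t]$. Then $\cN(t)\leq C(N_0)+C(N_1)t$. The time derivatives of $\lambda,\mu$ are bounded in $L^2$, so interpolation gives $N_-(t)\leq N_0+C(N_1)t^{1/(k+1)}$ for $t\leq1$. We choose $N_1$ large in terms of $N_0$, and then $T$ small. By \eqref{Coercive} and a continuity argument, $N\leq N_1$ on $[0,T]$, uniformly in $\varepsilon$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^k\times H^k\times\R)$ as the regularization and mollification are removed. The limit solves \eqref{Conformal} and has $N\leq N_1$ at every time.
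\end{proof}

\begin{corollary}\label{ContinuationCor}
Suppose that smooth data for a layer admit no global classical solution. Then they generate a classical solution on a finite interval $[0,T_{max})$ for which $N$ is locally bounded and \eqref{NormBlowup} holds. The same statement holds within the class of even solutions.
\end{corollary}

\begin{proof}
We first check that a solution of \eqref{Conformal} gives a classical solution. Since $\partial_te^f=(Fe^f)_\zeta$, there is a holomorphic map $Z$, equal to the given conformal map at time zero, with $Z_\zeta=e^f$ and $Z_t=Fe^f$. It maps the bottom of $\mathcal S_{\tau(t)}$ into the real axis, because $(F-i\tau')e^f$ is real there.

The vector field $\bar Re^{-f}-F$ has imaginary part $0$ on the top and $-\tau'$ on the bottom. Its flow $\Xi_t$ is therefore a diffeomorphism from the closure of $\mathcal S_{\tau(0)}$ onto that of $\mathcal S_{\tau(t)}$. Let
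\[
X(\cdot,t)=Z(\cdot,t)\circ\Xi_t\circ Z(\cdot,0)^{-1}.
\]
Each time derivative in \eqref{Conformal} costs at most two space derivatives, and $k\geq10$, so $X$ is $C^3$. Its velocity is $\bar R$, which is antiholomorphic in $z=x_1+ix_2$ on each sheet, and so $\det\nabla X=1$.

On each sheet, the second equation in \eqref{Conformal} says that $\partial_t(u_1-iu_2)=-\partial_z\Pi$. This is \eqref{Euler} with $p=\re\Pi-\frac12|u|^2-gx_2$. Taking $y=\im Z$, we have $p=-\sigma e^{-\lambda}\theta_\alpha=\sigma\kappa$ on the surface. Thus $X$ is a classical solution, and it is even if $\lambda$ is even and $\mu$ is odd.

Now apply Proposition \ref{LocalProp} repeatedly, restarting at times $t_1<t_2<\cdots$, with each step length chosen as a positive, nonincreasing function of the current value of $N$. By hypothesis $T_{max}=\lim t_j$ is finite, so $N(t_j)\to\infty$. Finally, the area $\int_{\mathcal S_\tau}e^{2\re f}=|\Omega|$ is conserved, and $|\re f|\leq\|\lambda\|_{L^\infty}$ in $\mathcal S_\tau$ by reflection and the maximum principle. Hence $\tau+1/\tau$ is controlled by $\|\lambda\|_{L^\infty}$, and \eqref{NormBlowup} follows.
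\end{proof}

\end{document}
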